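# Tight Communication Bounds for Approximate Nash Equilibria via Generalized Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that each player of a game knows only her own payoffs. We determine, up to a constant factor, how many bits the players must exchange to find an approximate Nash equilibrium. For every fixed number $k\ge2$ of players with $N$ actions each, and every sufficiently small constant $\varepsilon>0$, the randomized communication complexity of finding an $\varepsilon$-Nash equilibrium is $\Theta(N^k)$. Thus no protocol saves more than a constant factor over announcing the whole game. The best previous lower bound for two players was $N^{2-o(1)}$. Our proof is self-contained. It uses a generalized circuit with a constant number of gates whose variables range over a large alphabet. We also give a lower bound at an explicit accuracy: finding a $1/10$-well-supported Nash equilibrium of a two-player game requires $N^{\Omega(1)}$ bits.

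## 1 Introduction

**Generalized circuits and equilibria.** Most hardness results for approximate equilibria simulate a cyclic circuit inside a game [6, 10]. Deligkas, Fearnley, Hollender and Melissourgos [11] showed that three-valued logic suffices for this purpose. Kanellopoulos and Melissourgos [17] then located the exact tolerance, $1/6$, at which generalized circuits become tractable. In these results the difficulty comes from having many gates, and the conclusions depend on the hardness of PPAD. When many gates are packed into a two-player game, however, each receives only a small share of the payoff, and constant accuracy is lost.

We take the opposite regime. Our circuits have constantly many gates, and their variables range over a large alphabet. They fit into a game with few players at constant accuracy, and they yield unconditional lower bounds.

**The cost of reaching an equilibrium.** A player usually knows her own payoffs but not those of the others. Communication complexity measures the information that must be exchanged before an equilibrium is reached, and so it limits the speed of all uncoupled learning dynamics [8, 15].

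The players can always announce their rounded payoffs, which takes $O(N^k)$ bits. An approximate equilibrium, by contrast, can be described with $O(\log^2N)$ bits [18]. For two players and a small constant $\varepsilon$, Babichenko and Rubinstein [2] proved a lower bound of $N^{\Omega(1)}$, and Göös and Rubinstein [14] raised it to $N^{2-o(1)}$.

*Can the players do substantially better than announcing the whole game?*

### 1.1 Our contribution

They cannot, for any fixed number of players.

**Theorem 1.1.** For every $k\ge2$ there is an $\varepsilon_k>0$ such that, for every constant $0<\varepsilon\le\varepsilon_k$, the randomized communication complexity of finding an $\varepsilon$-Nash equilibrium of a $k$-player game with $N$ actions per player is $\Theta(N^k)$.

For $k=2$ this closes the gap left in [14]. For $k\ge3$ we are not aware of an earlier superquadratic communication lower bound at constant $\varepsilon$. One round of play can be simulated with $O(\log N)$ bits, so uncoupled dynamics need $\Omega(N^k/\log N)$ rounds in the worst case.

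The constant $\varepsilon_k$ is very small, as in [2, 14]. Our second result gives up the optimal exponent in exchange for an explicit accuracy.

**Theorem 1.2.** There is a $c>0$ such that finding a $1/10$-well-supported Nash equilibrium of an $N\times N$ game has randomized communication complexity $\Omega(N^c)$.

### 1.2 Our techniques

For Theorem 1.1, no step may lose more than a constant factor.

**A problem that is as hard as its length.** We start from the task of finding an unmatched element in a matching between $m$ pigeons and $m-1$ holes. Each pointer is split between two parties using inner products over a large field. The input has $O(m\log m)$ bits, and we show that $\Omega(m\log m)$ bits must be exchanged.

**A memory gate.** We store $\Theta(N^k/\log N)$ words of $\Theta(\log N)$ bits in one player's payoff table, so that constantly many gates can retrieve any of them. One gate spreads its probability over $\Theta(\log N)$ columns determined by the address. The best response to these columns is the stored word.

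**Following a line.** The matching defines an End-of-Line graph. Our circuit holds two of its nodes, each in constantly many registers, together with a real *height* for each. A node at full height pulls in its successor, and a node at middle height pulls in its predecessor. The circuit can be at rest only at an end of a line. No action has to carry a fingerprint of a whole node, so no superconstant overhead in the number of actions arises.

### 1.3 Further related work

Polylogarithmic communication suffices for a $0.382$-Nash equilibrium and for a $0.653$-well-supported one [9]; see also [12, 19]. For running time, Rubinstein [21] proved a conditional quasi-polynomial lower bound.

Several of our ingredients adapt known ideas.

- The randomized reduction in Section 3.2 follows Raz and Wigderson [20] and Göös and Pitassi [13].
- Lemma 3.2 combines the direct-sum method [3, 4] with a discrepancy argument in the spirit of [5, 7].
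- The memory table is a version of the associative memory of Willshaw, Buneman and Longuet-Higgins [22]. We access it through Althöfer's hide-and-seek game [1].
- A flow that runs forward along a path and backward beside it appears in Hirsch, Papadimitriou and Vavasis [16].
- Our Boolean gates have the three-valued semantics of [11], and Lemma 2.3 is a variant of the standard simulation of many players by few [6, 10].

**Organization.** Section 2 fixes the model. Section 3 proves the lower bound for the matching problem, Section 4 constructs the gates, and Section 5 proves Theorem 1.1. Section 6 proves Theorem 1.2.

## 2 Preliminaries

Logarithms are to base two. Throughout, $k$ is fixed, $q=2^\ell$ tends to infinity, and $\Sigma=\mathbb F_q$. Elements of $\Sigma$ are called *words*.

### 2.1 Games and protocols

Player $i$ has a payoff function $u_i:[N]^k\to[0,1]$. At a mixed profile, the *regret* of an action is the best-response payoff minus the payoff of that action. The profile is an *$\varepsilon$-Nash equilibrium* ($\varepsilon$-NE) if every player's expected regret is at most $\varepsilon$. It is *$\varepsilon$-well-supported* (an $\varepsilon$-WSNE) if every action in every support has regret at most $\varepsilon$.

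In the communication problem, player $i$ receives $u_i$. The players share public coins and write messages on a common blackboard. At the end each player outputs her own mixed strategy. The resulting profile must be an approximate equilibrium with probability at least $2/3$. The cost is the worst-case number of bits written.

**Lemma 2.1.** For every $\gamma>0$ there is an $\varepsilon>0$ such that players who have found an $\varepsilon$-NE can agree on a commonly known $\gamma$-WSNE using $O(N\log N)$ further bits.

*Proof.* Each player writes an approximation of her strategy within total variation distance $\varepsilon$. The written profile is an $\varepsilon'$-NE for $\varepsilon'=(2k+1)\varepsilon$. Each player then lists her actions of regret greater than $\sqrt{\varepsilon'}$. They have total probability at most $\sqrt{\varepsilon'}$. Deleting them and renormalizing changes the payoff of any action by at most $(k-1)\sqrt{\varepsilon'}$, so the result is a $2k\sqrt{\varepsilon'}$-WSNE. ∎

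### 2.2 Circuits over large alphabets

**Definition 2.2.** A *circuit* consists of *gates*, each owned by one of the $k$ players. A gate has a finite action set and a payoff that is a sum of *terms* with values in $[-4,4]$. A term depends on the gate's own action and on the action of at most one gate of each other player. The circuit has *size* $r$ if every player owns at most $r$ gates and every gate has at most $r$ terms.

A *solution* is an $\varepsilon_0$-WSNE of the game in which the gates act independently, where $\varepsilon_0=1/1000$.

**Lemma 2.3.** For every $r$ there is a $\gamma>0$ with the following property. A circuit of size $r$ with at most $n$ actions per gate can be turned into a $k$-player game with at most $r^2n$ actions per player, such that every $\gamma$-WSNE determines a solution. The payoffs of player $i$ depend only on the payoff functions of her own gates.

*Proof.* Add dummy gates so that each player owns exactly $r$. Player $i$ chooses one of her gates, an action for it, and a guess of the gate chosen by player $i+1$, with indices modulo $k$. Her payoff has two parts.

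1. She gains $\Lambda$ if her guess is correct, and loses $\Lambda$ if the guess of player $i-1$ is correct.
2. For each term of her chosen gate that reads $s$ other gates, she receives $r^s$ times its value, provided that those $s$ gates were all chosen.

The second part has absolute value at most $L=4r^k$.

Consider an $(\varepsilon_0/2)$-WSNE. Some gate of player $i$ is guessed with probability at most $1/r$. Hence every gate that she uses is guessed with probability at most $1/r+(2L+1)/\Lambda$. This bounds the success probability of player $i-1$. Every guess that he uses succeeds with probability within $1/\Lambda$ of the best guess. So no gate of player $i$ is chosen with probability above $1/r+(2L+2)/\Lambda$, and each is chosen with probability $1/r\pm r(2L+2)/\Lambda$.

Give each gate the conditional distribution of its action, given that it is chosen. If $\Lambda$ is a large enough constant, the expected second part is within $\varepsilon_0/4$ of the payoff in the circuit. Changing the action while keeping the gate and the guess leaves the first part unchanged. The conditional distributions therefore form a solution. Finally, rescale the payoffs to $[0,1]$. ∎

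## 3 A search problem of linear communication complexity

**Definition 3.1 (Unmatched).** Fix a constant $d$, a set $V\subseteq\Sigma^d\setminus\{0\}$ of size $m\ge2$, and $v_0\in V$. There is a *pigeon* for each name in $V$ and a *hole* for each name in $V\setminus\{v_0\}$.

Every pigeon $p$ has a pointer $f(p)\in\Sigma^d$, and every hole $h$ has a pointer $g(h)\in\Sigma^d$. Each word of each pointer is an inner product $\langle x,y\rangle$ of two vectors in $\Sigma^{t}$, where $t=1007$. Alice holds the *share* $x$ and Bob holds the share $y$.

We call $p$ and $h$ *matched* if $f(p)=h$ and $g(h)=p$. The task is to output a pigeon or a hole that is not matched.

In this section, the output of a protocol is determined by its messages and public coins.

### 3.1 An OR of inner products

**Lemma 3.2.** Alice holds $x_1,\dots,x_M\in\Sigma^{1004}$ and Bob holds $y_1,\dots,y_M\in\Sigma^{1004}$. Suppose that a protocol accepts

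- with probability at least $0.6$ when $\langle x_i,y_i\rangle=0$ for all $i$, and
- with probability at most $0.5$ when one of these products is $1$ and the others are $0$.

If $q$ is large enough, the protocol uses more than $M\ell$ bits.

*Proof.* Assume that it uses at most $M\ell$ bits. Let $U$ be uniform on pairs of vectors in $\Sigma^{1004}$, and let $\nu_c$ be $U$ conditioned on $\langle x,y\rangle=c$. For $c\in\{0,1\}$ this event has probability $(1+o(1))/q$. For $c=0$ it has probability at least $1/q$, so $D(\nu_0\|U)\le\ell$.

*Reduction to one coordinate.* Draw the pairs $(X_i,Y_i)$ independently from $\nu_0$, and let $\Pi$ consist of the public coins and the messages. The chain rule and the independence of the pairs give
$$\sum_i I(X_i;\Pi\mid X_{<i},Y_{\ge i})\le\sum_i I(X_i;\Pi\mid X_{<i},Y_1,\dots,Y_M)\le M\ell .$$
Symmetrically, $\sum_i I(Y_i;\Pi\mid X_{\le i},Y_{>i})\le M\ell$. Fix an $i$ for which the two summands add up to at most $2\ell$.

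Given one pair $(x,y)$, the parties place it in coordinate $i$ and sample $X_{<i}$ and $Y_{>i}$ publicly. They sample their remaining vectors privately from the appropriate conditional distributions and run the protocol. Let $\tau$ record all public randomness and all messages. Then
$$\Pr[\tau\mid x,y]=a_\tau(x)\,b_\tau(y)$$
for nonnegative functions $a_\tau,b_\tau$. This protocol accepts with probability at least $0.6$ under $\nu_0$, and at most $0.5$ under $\nu_1$. For $(X,Y)\sim\nu_0$,
$$I(X,Y;\tau)\le I(X;Y)+I(X;\tau\mid Y)+I(Y;\tau\mid X)\le3\ell .$$
So the posterior $P_\tau$ of $(X,Y)$ given $\tau$ satisfies
$$\mathbb E_\tau D(P_\tau\|U)=I(X,Y;\tau)+D(\nu_0\|U)\le4\ell .$$

*Truncation.* Let $\bar a_\tau,\bar b_\tau$ be the uniform averages of $a_\tau,b_\tau$, and put $K=q^{500}$. Obtain $a'_\tau$ from $a_\tau$ by replacing all values above $K\bar a_\tau$ with zero, and define $b'_\tau$ likewise.

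The event $a_\tau(x)>K\bar a_\tau$ has $U$-probability at most $1/K$. For every event $E$ we have $D(P\|U)\ge P(E)\log(1/U(E))-1$. Under $\nu_0$, therefore, truncation affects $a_\tau(X)$ with probability at most $(4\ell+1)/(500\ell)\le0.01$. The same holds for $b_\tau(Y)$. Writing $p_c(\tau)=\mathbb E_{\nu_c}[a'_\tau b'_\tau]$, we get
$$\sum_{\tau\text{ accepting}}p_0(\tau)\ge0.58,\qquad\sum_{\tau\text{ accepting}}p_1(\tau)\le0.5. \tag{1}$$

*Discrepancy.* Let $\chi$ be a nontrivial additive character of $\Sigma$. The matrix $\chi(\langle x,y\rangle)$ has orthogonal rows, and $\mathbb E_U[(a'_\tau)^2]\le K\bar a_\tau^2$, and likewise for $b'_\tau$. Hence
$$\bigl|\mathbb E_U[a'_\tau(x)b'_\tau(y)\chi(\langle x,y\rangle)]\bigr|\le q^{-502}K\bar a_\tau\bar b_\tau .$$
Expanding the indicator of $\langle x,y\rangle=c$ in characters gives
$$\bigl|q\,\mathbb E_U[a'_\tau b'_\tau\mathbf 1_{\langle x,y\rangle=c}]-\mathbb E_U[a'_\tau b'_\tau]\bigr|\le\bar a_\tau\bar b_\tau/q .$$
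Since $\sum_\tau\bar a_\tau\bar b_\tau=1$, it follows that $\sum_\tau|p_0(\tau)-p_1(\tau)|=o(1)$. This contradicts (1). ∎

### 3.2 The reduction

**Theorem 3.3.** For large $q$, every protocol that solves Unmatched with probability at least $0.6$ uses more than $(m-1)\ell$ bits.

*Proof.* Take an input of Lemma 3.2 with $M=m-1$, and put $z_i=\langle x_i,y_i\rangle$. Using public coins, list the pigeons as $p_0,\dots,p_M$ and the holes as $h_1,\dots,h_M$ in uniformly random order. We create the pointers
$$f(p_0)=0,\qquad f(p_i)=(1-z_i)h_i,\qquad g(h_i)=(1-z_i)p_i .$$

No communication is needed. A word $(1-z_i)w$ with $w$ public is the inner product of the nonzero vectors $(-wx_i,w,1,0)$ and $(y_i,1,0,1)$ in $\Sigma^t$. For $f(p_0)$, take $w=0$.

Independently for each word, the parties replace its shares $(x,y)$ by $(Gx,G^{-\top}y)$, where $G$ is a public uniformly random invertible matrix. Invertible matrices act transitively on the pairs of nonzero vectors with a given inner product. So the distribution of the final shares depends only on $(f,g)$.

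Run the protocol and accept if it outputs the pigeon $p_0$. If all $z_i$ vanish, then $p_0$ is the only unmatched element, and we accept with probability at least $0.6$. If exactly one $z_i$ equals $1$, the unmatched pigeons are $p_0$ and $p_i$. Conditioned on $(f,g)$, each of these two pigeons is equally likely to be $p_0$, so we accept with probability at most $1/2$. Now apply Lemma 3.2. ∎

## 4 The gates

A *signal* is a function of the action of one gate. In a solution, $W(z)$ denotes the probability that the signal $W$ takes the value $z$. If $W(z)=1$, we call $W$ *pure* and write $W=z$. A *bit* is a signal with values in $\{0,1\}\subseteq\Sigma$. Constants are supplied by gates with a single action. Every gate below has at most $q^2$ actions.

### 4.1 Words and bits

The stated properties of the following gates hold in every solution. Each follows directly by comparing payoffs.

**Function.** The inputs are $W_1,W_2$. The actions are pairs of words $(z_1,z_2)$, with payoff $W_1(z_1)+W_2(z_2)$. If both inputs are pure, the gate plays their pair of values. Any public function of this pair is then a pure signal.

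**Threshold.** Action $0$ has payoff $0$. Action $1$ has payoff $L$, an affine function of the probabilities of at most two bits. The output, written $[L>0]$, is $1$ if $L\ge0.01$ and is $0$ if $L\le-0.01$.

In particular, $[W_1(1)+W_2(1)>3/2]$ is an AND gate. It outputs $1$ if both inputs are $1$, and it outputs $0$ if one input is $0$, even when the other is not pure. Replacing $3/2$ by $1/2$ gives the dual OR gate.

**Switch.** The inputs are a word signal $W$ and a bit $e$. A word $z$ has payoff $W(z)$, and an extra action *off* has payoff $3e(0)-1$.

- If $e=0$, the gate plays *off*.
- If $e=1$, it never plays *off*.
- If $W(z)>0.6$, it plays no word other than $z$, whatever $e$ is.

**Test.** The inputs are $W,W'$. A word $z$ has payoff $(W(z)+W'(z))/2$, and an extra action *no* has payoff $0.9$. The bit $\mathrm{Eq}(W,W')$ indicates that the action is a word.

- It is $1$ if $W$ and $W'$ are pure and equal.
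- It is $0$ if $W(z)+W'(z)\le1.6$ for every $z$.

### 4.2 The memory gate

Put
$$\rho=2^{-8k-13},\qquad C=\lfloor q/\ell\rfloor,\qquad S=\lfloor\rho qC\rfloor=\Theta(q^2/\ell).$$
Identify $[S]$ with a subset of $\Sigma^2$. A *memory* is an array of words indexed by a *block* in $\Sigma^{2k-2}$ and a *cell* in $[S]$. An address thus consists of $2k$ words, and a memory holds $\Theta(q^{2k})$ bits.

**Lemma 4.1.** Let players 1 and 2 each hold a memory. For each memory there is a gadget with $O(1)$ gates, constructed using public coins, in which only the payoff of one gate of the holder depends on the memory. With probability $1-o(1)$ over the coins, the following holds in every solution and for every copy of either gadget: if the input is a pure address, then the output is pure and equals the word stored there.

*Proof.* For every cell $a$, choose a mask $r_a\in\Sigma$ and numbers $c_{a,1},\dots,c_{a,\ell}\in[C]$, all independently and uniformly.

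*The table.* Consider a block $b$ whose cell $a$ stores $\sigma_a$. Define a $0/1$ matrix $M_b$ with rows indexed by $\Sigma$ and columns indexed by $[\ell]\times[C]$. Assign cell $a$ to row $\sigma_a+r_a$, and put ones in the columns $(j,c_{a,j})$, $j\in[\ell]$, of this row. All remaining entries are zero.

We claim that with probability $1-o(1)$, for all blocks $b$ of both memories, all cells $a$ and all rows $\sigma\ne\sigma_a+r_a$,
$$\bigl|\{j:M_b[\sigma,(j,c_{a,j})]=1\}\bigr|\le\ell/4. \tag{2}$$
The number of cells assigned to a row is binomial with mean at most $\rho C$. By the Chernoff bound it exceeds $2\rho C$ with probability at most $e^{-\rho C/3}$. So, with probability $1-o(1)$, no row of any block receives more than $2\rho C$ cells.

Fix such masks. For given $b,a,\sigma$, the $\ell$ events counted in (2) are independent, and each has probability at most $2\rho$. Thus (2) fails with probability at most $2^\ell(2\rho)^{\ell/4}=q^{-2k-2}$. There are at most $2q^{2k+1}$ triples $(b,a,\sigma)$, which proves the claim.

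*The gadget.* Write the requested block as $b=(u,w,v_3,\dots,v_k)$, where $u,w\in\Sigma$ and $v_i\in\Sigma^2$. For $i\ge3$, a function gate of player $i$ holds $v_i$. Another function gate holds the requested cell $a$. There are three further gates. The holder of the memory owns the seeker and the reader, and the other one of players 1 and 2 owns the hider.

- The *hider* chooses $(w',j,c)\in\Sigma\times[\ell]\times[C]$. Its payoff is $2\cdot\mathbf 1_{w'=w}+2\cdot\mathbf 1_{c=c_{a,j}}-\mathbf 1_{j\in J}$.
- The *seeker* chooses $J\subseteq[\ell]$ of size $\lceil\ell/4\rceil$. Its payoff is $\mathbf 1_{j\in J}$.
- The *reader* chooses $(u',\sigma)\in\Sigma^2$. Its payoff is $2\cdot\mathbf 1_{u'=u}+M_{(u',w',v_3,\dots,v_k)}[\sigma,(j,c)]$.

The last term reads exactly one gate of each other player, as Definition 2.2 allows.

*Correctness.* Suppose that the address is pure. The hider then uses only actions $(w,j,c_{a,j})$, because they earn at least $3$ and all others earn at most $2$.

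Some $j$ lies in $J$ with probability at most $1/2$. So every $j$ used by the hider lies in $J$ with probability at most $1/2+\varepsilon_0$, which bounds the seeker's expected payoff. Since the seeker is within $\varepsilon_0$ of a best response, every set of at most $\lceil\ell/4\rceil$ indices has probability at most $1/2+2\varepsilon_0$ under the hider.

The reader earns $3$ from $(u,\sigma_a+r_a)$. By (2), every other action earns at most $5/2+2\varepsilon_0$. So the reader is pure, and function gates compute $r_a$ and subtract it. ∎

## 5 The optimal lower bound

### 5.1 The graph

Take $d=2k$ and $V=\Sigma^{2k-2}\times E$, where $E\subseteq\Sigma^2\setminus\{0\}$ has size $\lfloor S/(2dt)\rfloor$. Then
$$m=|V|=\Theta(q^{2k}/\ell). \tag{3}$$
Player 1 takes Alice's input for Unmatched, and player 2 takes Bob's. Each name $(b,e)\in V$ accounts for at most $2dt$ words of a player's input. She stores them in cells of block $b$ reserved for $e$. Each input therefore fits into one memory.

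Define a directed graph with nodes $(p,0),(p,1)$ for every pigeon $p$, and $(h,2),(h,3)$ for every hole $h$. Its arcs are
$$(p,0)\to(p,1),\qquad (h,2)\to(h,3)\to(h,0),$$
and $(p,1)\to(h,2)$ whenever $p$ and $h$ are matched. Here $(h,0)$ belongs to the pigeon that has the same name as $h$.

All in-degrees and out-degrees are at most one, and there is no cycle of length two. Call a node *even* or *odd* according to its last coordinate; every arc joins nodes of opposite parity. The node $\mathsf{start}=(v_0,0)$ has no predecessor. An *end* is any other node that lacks a predecessor or a successor. Every end names an unmatched element.

A *label* is a string of $d+1$ words, and we encode nodes as labels. Let $\mathsf{succ}$ and $\mathsf{pred}$ map a node to its successor and predecessor. They return a fixed non-node label if that neighbor is missing or if the input is not a node.

Both maps can be computed with $O(1)$ function gates and memory gadgets: retrieve the shares of a pointer, form the inner products, and check the reverse pointer in the same way. Addresses that are out of range are replaced by a fixed address. When the input label is pure, the output is pure and correct.

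### 5.2 The circuit

There are two *banks*, $A$ and $B$. Each has $d+1$ *registers*, which are gates with action set $\Sigma$, and one threshold gate called its *height gate*. The *heights* $\alpha$ of $A$ and $\beta$ of $B$ are the probabilities that their height gates output $1$.

Bank $A$ is meant for even nodes and bank $B$ for odd nodes. A bank *holds a node* if its registers are pure and spell a node of its parity. We describe the gates of $A$. Those of $B$ are obtained by exchanging $A$ with $B$, $\alpha$ with $\beta$, and even with odd.

**Registers.** There are three *candidate* labels, each with an enabling bit.

| Candidate | Enabling bit |
|---|---|
| $\mathsf{start}$ | $[\beta<3/16]$ |
| $\mathsf{pred}(B)$ | $[\beta>3/16]\wedge[\beta<11/16]$ |
| $\mathsf{succ}(B)$ | $[\beta>11/16]$ |

For a register $X$, let $G_1,G_2,G_3$ be switches whose inputs are the corresponding words of the candidates and their enabling bits. Let $G_0$ be a switch with inputs $X$ and $[\alpha>1/8]$. The payoff of the word $z$ for $X$ is
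$$4G_0(z)+G_1(z)+G_2(z)+G_3(z).$$
A candidate is *selected* if it is pure, its enabling bit is $1$, and the other two enabling bits are $0$.

**Heights.** For a label $L$, let $\mathrm{Is}(A,L)$ be the AND of the tests $\mathrm{Eq}$ between the registers of $A$ and the corresponding words of $L$. In particular, $\mathrm{Is}(A,A)$ tests purity. Let $\mathrm{Node}(A)$ be a bit, computed by function gates, that indicates whether $A$ spells an even node. Define
$$
\begin{aligned}
C_1&=\mathrm{Is}(A,A)\wedge[\alpha>\tfrac12]\wedge\bigl([\alpha>\beta+\tfrac18]\vee\mathrm{Is}(A,\mathsf{succ}(B))\bigr),\\
C_2&=\mathrm{Is}(A,\mathsf{succ}(B))\wedge[\beta>\tfrac34],\\
C_3&=\mathrm{Is}(A,\mathsf{pred}(B))\wedge[\beta>\tfrac14]\wedge[\beta<\tfrac58],\\
C_4&=\mathrm{Is}(A,\mathsf{start})\wedge[\beta<\tfrac18],\\
\mathrm{Up}&=\mathrm{Node}(A)\wedge(C_1\vee C_2\vee C_3\vee C_4).
\end{aligned}
$$
The height gate is $[\mathrm{Up}(1)>1/2]$. Thus $\mathrm{Up}=1$ forces $\alpha=1$, and $\mathrm{Up}=0$ forces $\alpha=0$.

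**Ownership.** Player 1 owns the registers and the height gates. Player 2 owns the switches, the tests, and the thresholds that read heights. The wires from registers to the switches $G_0$ and to the tests, from switches to registers, and from heights to thresholds are direct.

On all other wires outside the memory gadgets, we use only the fact that a pure signal arrives unchanged. If such a wire joins two gates of the same owner, we insert an identity function gate owned by another player. The circuit then satisfies Definition 2.2, and its size depends only on $k$.

### 5.3 Correctness of the circuit

Assume that the memory gadgets are correct, and fix a solution.

**Lemma 5.1.** Let $X$ be a register of $A$. The same statements hold for $B$.

1. If $\alpha\ge0.2$, then $X$ is pure or $X(z)\le0.6$ for all $z$.
2. If a candidate is selected and $w$ is its word for $X$, then $X=w$ or $X(w)\le0.6$.
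3. If a candidate is selected and $\alpha=0$, then the registers of $A$ are pure and spell that candidate.

*Proof.* For (1), suppose that $X(z)>0.6$. The bit $[\alpha>1/8]$ is $1$, so $G_0=z$. Then $z$ earns at least $4$ and every other word earns at most $3$. Hence $X=z$.

For (2) and (3), one of $G_1,G_2,G_3$ equals $w$ and the other two are off. If $X(w)>0.6$ or $\alpha=0$, then $G_0$ plays no word other than $w$. So $w$ earns at least $1$, every other word earns $0$, and $X=w$. ∎

**Lemma 5.2.** A bank of positive height holds a node.

*Proof.* By symmetry, consider $A$. Suppose first that $\alpha\ge0.2$. If a register $X$ is not pure, Lemma 5.1(1) gives $X(z)\le0.6$ for all $z$. Every test that reads $X$ then outputs $0$, whatever its other input is. All four clauses are $0$, so $\alpha=0$, a contradiction. The registers are therefore pure. If they did not spell an even node, $\mathrm{Node}(A)=0$ would again force $\alpha=0$.

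Now let $0<\alpha<0.2$. Then $C_1=0$, so one of $C_2,C_3,C_4$ is not the pure bit $0$. Respectively,
$$\beta>0.74,\qquad 0.24<\beta<0.635,\qquad\text{or}\qquad\beta<0.135 .$$
In the first two cases $B$ holds a node, by the previous paragraph. In all three cases, then, the candidate named in that clause is selected.

By Lemma 5.1(2), each register either equals the corresponding word of the candidate or makes its test output $0$. The latter would make the clause $0$. So the registers are pure, and they spell an even node as before. ∎

**Lemma 5.3.** One of the banks holds an end.

*Proof.* Suppose not. We distinguish cases according to the heights.

*Both heights are zero.* By Lemma 5.1(3), $A$ holds $\mathsf{start}$. Then $C_4=1$ and $\alpha=1$, a contradiction.

*Exactly one height is positive.* Let that bank have height $\eta$ and hold the node $v$. Its clauses $C_2$ and $C_3$ are $0$. If $v=\mathsf{start}$, then $C_4=1$ and $\eta=1$. If $v\ne\mathsf{start}$, then $C_4=0$, while $C_1=0$ for $\eta\le0.49$ and $C_1=1$ for $\eta\ge0.51$. So either $\eta=1$, or else $v\ne\mathsf{start}$ and $0.49<\eta<0.51$.

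By Lemma 5.1(3), the other bank holds the successor of $v$ in the first case and the predecessor of $v$ in the second. This neighbor exists because $v$ is not an end. Clause $C_2$ or $C_3$ of that bank is then $1$, although its height is zero. This is a contradiction.

In the remaining cases both heights are positive. Both banks hold nodes, so all the bits $\mathrm{Is}$ and $\mathrm{Node}$ are pure and correct.

*The two nodes are not adjacent.* Clauses $C_2$ and $C_3$ are $0$ for both banks, and $C_4=0$ for $B$. So clause $C_1$ of $B$ is not $0$, which requires $\beta>0.49$ and $\beta>\alpha$. Then clauses $C_1$ and $C_4$ of $A$ are also $0$. Hence $\alpha=0$, a contradiction.

*The two nodes are adjacent.* Let $\eta_1$ be the height of the earlier node and $\eta_2$ that of the later one.

If $\eta_2\ge0.51$ or $\eta_1\ge0.76$, then clause $C_1$ or $C_2$ of the later bank is $1$, so $\eta_2=1$. As there is no cycle of length two, all clauses of the earlier bank are then $0$. This contradicts $\eta_1>0$. Hence $\eta_2<0.51$ and $\eta_1<0.76$.

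If $\eta_2\ge0.26$, clause $C_3$ of the earlier bank forces $\eta_1=1$, which is impossible. So $\eta_2<0.26$. Then clauses $C_1,C_3,C_4$ of the later bank are $0$, and its clause $C_2$ cannot be $0$. This gives $\eta_1>0.74$. But now clause $C_1$ of the earlier bank forces $\eta_1=1$, which is again impossible. ∎

### 5.4 The reduction

*Proof of Theorem 1.1.* For the upper bound, every player writes her payoffs rounded to within $\varepsilon/2$. All players then select the same exact equilibrium of the rounded game. This uses $O(N^k)$ bits.

For the lower bound, let $r$ be the size of the circuit of Section 5.2. Take $\gamma$ from Lemma 2.3, and then $\varepsilon_k$ from Lemma 2.1. Given $N$, let $q$ be the largest power of two with $r^2q^2\le N$.

From an instance of Unmatched, build the circuit and the game of Lemma 2.3. Duplicate actions until each player has exactly $N$. Given the public coins, Alice knows the payoffs of player 1, Bob knows those of player 2, and all other payoffs are public. Alice and Bob can therefore simulate any protocol for this game.

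Suppose that a protocol finds an $\varepsilon_k$-NE with $c$ bits. After $O(N\log N)$ further bits, both parties know the same solution of the circuit. By Lemmas 4.1 and 5.3, with probability $2/3-o(1)$ one of its two banks holds an end. Exchanging $O(\ell)$ bits of shares identifies that bank, and hence an unmatched element. Theorem 3.3 and (3) give
$$c+O(N\log N)>(m-1)\ell=\Omega(q^{2k})=\Omega(N^k).$$
Since $k\ge2$, we conclude that $c=\Omega(N^k)$. ∎

## 6 An explicit constant

We now prove Theorem 1.2 by a direct reduction from Unmatched, with $d=1$ and $V=\Sigma\setminus\{0\}$. Write $x_v,y_v$ for the shares of the pointer of a pigeon or hole $v$. The shares of a nonexistent element are defined to be zero.

### 6.1 The game

A *record* has a type in $\mathbb Z_{50}$ and contains names and claimed values of shares. Records of types $0,\dots,42$ contain only a pigeon $p$. Types $42,43,\dots,49,0$ have the successive forms
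$$
\begin{gathered}
(p)\to(p,x_p)\to(p,x_p,y_p)\to(p,x_p,y_p,x_h)\to(p,h,x_p,y_p,x_h,y_h)\\
\to(h,y_p,x_h,y_h)\to(h,x_h,y_h)\to(h,y_h)\to(h).
\end{gathered}
$$
In type 45, $h$ is computed from the claimed $x_p,y_p$. In types 46 to 49, $h$ is a hole. In type 47, $p$ is computed from the claimed $x_h,y_h$. In type 46, the claimed shares must show that the pigeon $p$ and the hole $h$ are matched. A record is *true* if all its claims are correct.

A *move* is a pair of records of consecutive types that agree on their common names and claims. We call the two records its *tail* and its *head*. Alice owns the moves whose tail has even type, and Bob owns the rest. Thus a move adds or removes only claims about its owner's shares.

A move is *legal* if all its claims about its owner's shares are correct. Two facts follow.

- A record shared by a legal move of Alice and a legal move of Bob is true.
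- If one record of a legal move is true, then so is the other.

Call a move between true records a *position*. Positions form directed paths and cycles with alternating owners, and every cycle has at least 50 positions. One path begins at the record $(v_0)$ of type 0. Its first two positions, called $0$ and $1$, are public. Every other endpoint of a path names an unmatched element.

An action is a move together with a *mode*. An illegal move pays its owner $0$. A legal move pays as follows.

| Mode | Opponent's head is my tail | Opponent's tail is my head | Otherwise |
|---|---|---|---|
| forward | $1$ | $0.6$ | $0$ |
| backward | $0.48$ | $0.88$ | $0.48$ |
| safe (positions 0 and 1 only) | $0.62$ | $0.62$ | $0.62$ |

Each player's payoffs depend only on her own input, and there are $q^{O(1)}$ actions.

### 6.2 Correctness of the game

**Lemma 6.1.** In a $1/10$-WSNE, each player uses at most 21 moves, all of them positions. One of the used positions contains an endpoint that names an unmatched element.

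*Proof.* Every used action earns at least $0.52$, because the safe mode earns $0.62$. So every used move is legal. Unless it is position 0 or 1, it must also share a record with a used move of the opponent. It is therefore a position.

Let $l$ and $r$ be the probabilities of the predecessor and the successor of a position. The forward mode earns $l+0.6r$ there, and the backward mode earns $0.48+0.4r$. Every used position other than 0 and 1 thus has $l+r\ge0.1$. These sums add up to at most $2$ for each player, which gives the bound of 21. In particular, no cycle is used in its entirety.

Suppose that the last assertion fails. Then every used position has a successor, and every used position except 0 has a predecessor.

*Case 1: every position except possibly 0 has probability at most $0.63$.* The owner of position 1 uses some other position. Follow successors from there for as long as they are used. We reach a used position $i\notin\{0,1\}$ with $r=0$ and $l\le0.63$.

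It earns at most $\max\{l,0.48\}$, so $l\ge0.52$. Hence $i-1$ is used and $i-2$ exists. The backward mode at $i-2$ earns $0.48+0.4l\ge l+0.102$, a contradiction.

*Case 2: some position $j\ne0$ has probability $\mu>0.63$.* Let $P$ own $j$, and let $Q$ be the opponent. Player $Q$ can earn $0.48+0.4\mu>0.732$ at $j-1$. At positions other than $j\pm1$ she earns at most $0.48+0.4\cdot0.37=0.628$. So she puts some probability $\theta$ on $j-1$ and the rest on $j+1$.

Player $P$ can then earn $\max\{0.6+0.4\theta,\ 0.88-0.4\theta\}\ge0.74$ at $j$. At positions other than $j$ and $j+2$ he earns at most $\max\{0.62,\ 0.48+0.4\theta\}$, which is smaller by at least $0.12$. So he uses only $j$ and $j+2$.

Now $Q$ can earn $0.6+0.4\mu$ at $j+1$, but at most $0.48+0.4\mu$ at $j-1$. Hence $\theta=0$. Then $j+2$ exists and gives $P$ the payoff $1$, while $j$ gives him at most $0.88$. This is a contradiction. ∎

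*Proof of Theorem 1.2.* After finding a $1/10$-WSNE, the players announce their used moves and check the elements named in them, using $O(\ell)$ bits. By Lemma 6.1 this solves Unmatched. Theorem 3.3 then gives a lower bound of $\Omega(q\log q)$ bits for games with $q^{O(1)}$ actions. ∎

## 7 Conclusions

For any fixed number of players, finding a sufficiently accurate approximate equilibrium costs as much communication, up to a constant factor, as announcing the game. The proof needs only a constant-size circuit, once its variables may hold words and its gates may read the players' payoff tables.

We have not determined how the complexity depends on the accuracy. For two players, the largest accuracy parameter at which well-supported equilibria require polynomial communication is at least $1/10$. The range in which quadratic communication is necessary may be much smaller. Locating either threshold exactly, as [17] does for the tolerance of generalized circuits, remains open.
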